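\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=28mm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\capa}{\operatorname{cap}}
\newcommand{\hm}{\mathrm{hm}}
\newcommand{\es}{\mathrm{es}}
\newcommand{\bes}{\overline{\mathrm{es}}}
\newcommand{\DD}{\mathbb D}
\newcommand{\An}{\mathbb A}
\newcommand{\cM}{\mathcal M}

\begin{document}

\title[The finite vacant set and the quantum sphere]{The finite vacant set of two-dimensional random interlacements and the quantum sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Comets, Popov and Vachkovskaia (2016) showed that the vacant set of two-dimensional random interlacements at level $\alpha$ is finite for $\alpha>1$, although its mean size is infinite up to $\alpha=2$. We determine the tail of its size for every $\alpha>1$. The probability of having more than $s$ points is asymptotic to $C_\alpha s^{1-\alpha}$, with an explicit constant. Conditioned to be large, the set converges to the Liouville quantum sphere with $\gamma=2/\sqrt\alpha$ after rescaling, and to the vacant set at level $1/\alpha$ near the origin.
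\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the set of unvisited sites around a late point of a two-dimensional random walk. Run a simple random walk on a large torus up to $\alpha$ times its cover time, and condition the origin to be unvisited. The unvisited set then converges locally to a random set $V^\alpha\subset\mathbb Z^2$, the vacant set of two-dimensional random interlacements \cite{CPV}. For every $\alpha>1$ we obtain the asymptotic form of
\begin{equation}\label{tail}
P(|V^\alpha|>s),\qquad s\to\infty,
\end{equation}
and the scaling limit of $V^\alpha$ on this event.

Dembo, Peres, Rosen and Zeitouni \cite{DPRZ} proved that late points in two dimensions cluster on all scales. Comets, Popov and Vachkovskaia \cite{CPV} introduced $V^\alpha$ to describe this clustering, and found two transitions. The set is infinite for $\alpha<1$ and finite for $\alpha>1$, but its mean size is finite only for $\alpha>2$. They explained the intermediate range heuristically, by rare shortages of trajectories at large scales. Comets and Popov \cite{CP} and Collin and Popov \cite{CoP} showed that $V^1$ is infinite. The distribution of the size in the finite phase was left undetermined. To our knowledge, even the exponent in \eqref{tail} has not been obtained.

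Much more is known before the cover time. For the walk in a wired domain, Abe and Biskup \cite{AB} proved that the unvisited sites converge to a Liouville measure. Their theorem is an essential input here, but it does not apply directly. First, $\alpha>1$ lies beyond the cover time, and the event in \eqref{tail} is produced at a random scale. Second, the excursions of interlacements through a disc are dependent, and a coupling with independent excursions in total variation is too weak for events of vanishing probability. We therefore prove a comparison in every $L^m$ norm, by a counting argument.

The limit that we find is the quantum sphere of Duplantier, Miller and Sheffield \cite{DMS}, which is usually associated with large random planar maps. Here it arises from a simple random walk on the flat lattice. In particular, the constant in \eqref{tail} is given by the Liouville reflection coefficient, which Kupiainen, Rhodes and Vargas \cite{KRV} computed in their proof of the DOZZ formula.

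\section{Known results and main results}

Let $B(r)=\{x\in\mathbb Z^2:|x|<r\}$. The potential kernel of the simple random walk satisfies
\[
a(x)=\frac2\pi(\log|x|+\kappa)+O(|x|^{-2}),\qquad \kappa=\gamma_E+\tfrac12\log8,
\]
where $\gamma_E$ is Euler's constant. For a finite set $F\ni0$, let $\hm_F$ be its harmonic measure from infinity, and put $\capa F=\sum_xa(x)\hm_F(x)$. Capacity is invariant under translations. The set $V^\alpha$ contains $0$, and its law is determined by
\[
P(F\subset V^\alpha)=\exp(-\pi\alpha\capa F),\qquad 0\in F.
\]
From now on $\alpha>1$, so that $V:=V^\alpha$ is almost surely finite \cite[Theorem 2.5]{CPV}. We put
\[
p=\alpha-1,\qquad \gamma=\frac2{\sqrt\alpha},\qquad \beta=2\sqrt\alpha,\qquad v=2-\frac{\gamma^2}2=\frac{p\gamma^2}2 .
\]

\begin{thm}\label{t1}
For every $\alpha>1$, we have $P(|V^\alpha|>s)\sim C_\alpha s^{1-\alpha}$ as $s\to\infty$, where
\[
C_\alpha=\frac{\alpha}{(\alpha-1)\Gamma(\alpha)}
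\Big(\frac{\pi}{8e^{2\gamma_E}}\Big)^{\alpha-1}
\Big(\frac{\Gamma(1/\alpha)}{\Gamma(1-1/\alpha)}\Big)^{\alpha}.
\]
In particular, for $q>0$, $E|V^\alpha|^q<\infty$ if and only if $\alpha>q+1$.
\end{thm}

We next recall the quantum sphere \cite{DMS}. Let $X^\perp$ be the centered Gaussian field on $\mathbb C$ with covariance $\log\big((|x|\vee|y|)/|x-y|\big)$, and let
\[
\Xi(dx)=e^{\gamma X^\perp(x)-\gamma^2E[X^\perp(x)^2]/2}\,|x|^{-2}dx
\]
be its multiplicative chaos. Let $(\omega^*(t))_{t\ge0}$ and $(\omega^*(-t))_{t\ge0}$ be Brownian motions from $0$ with variance parameter $\gamma^2$ and drift $-v$, conditioned to stay negative. We take them independent of each other and of $\Xi$. Put $\nu(dx)=e^{\omega^*(\log|x|)}\Xi(dx)$ and $|\nu|=\nu(\mathbb C)$. The \emph{unit area quantum sphere} is $\nu/|\nu|$ under the law weighted by $|\nu|^p/E|\nu|^p$. We dilate it so that the unit disc has mass $1/2$, and call the result $\boldsymbol\mu_\gamma$.

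Let $r_V$ be the least $r$ such that $\{|x|\le r\}$ contains at least half of $V$, and put
\[
k_s=\frac{\log s}{v}=\frac{\alpha\log s}{2(\alpha-1)},\qquad
\sigma_s^2=\frac{\alpha\log s}{2(\alpha-1)^3}.
\]

\begin{thm}\label{t2}
Let $\alpha>1$. Conditionally on $|V|>s$, as $s\to\infty$,
\[
\Big(\frac{|V|}s,\ \frac{\log r_V-k_s}{\sigma_s},\ \frac1{|V|}\sum_{x\in V}\delta_{x/r_V},\ V\Big)
\Longrightarrow\big(\mathcal P,\ \mathcal N,\ \boldsymbol\mu_\gamma,\ V^{1/\alpha}\big).
\]
The four limits are independent, $P(\mathcal P>t)=t^{1-\alpha}$ for $t\ge1$, and $\mathcal N$ is standard normal. We use the weak topology for measures and the product topology for subsets of $\mathbb Z^2$.
\end{thm}

\begin{rem}
The transitions at $\alpha=1$ and $\alpha=2$ are thus the cases $q\downarrow0$ and $q=1$ of one family. The last coordinate in Theorem \ref{t2} gives a duality $\alpha\leftrightarrow1/\alpha$ between the finite and the infinite phase. Every $\gamma\in(0,2)$ occurs, and $\gamma=\sqrt{8/3}$ corresponds to $\alpha=3/2$.
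\end{rem}

We now describe the steps of the proof.

(I) Comparison with a wired walk. In a disc of radius about $e^k$, we compare $V$ with the unvisited set of a wired walk run to a random level $u$ (Proposition \ref{comp}). The law of $u$ is explicit and is concentrated near $\beta k$, which is beyond the cover level $2k$.

(II) Summation over scales. The main contribution to \eqref{tail} comes from $k\approx k_s$ and $u\approx\gamma k$ (Lemma \ref{sum}). This level is before the cover level, so \cite{AB} applies. After summation over $k$, the logarithm $y$ of the mass has the weight $e^{-py}dy$. This is the weight in the definition of the quantum sphere.

(III) Recovery of the total mass. We write a function of $|V|$ as a telescoping sum over annuli, as in Goldie's implicit renewal theory \cite{Gol}. It remains to exclude that the mass is spread over many scales (Lemma \ref{small}).

\section{Basic properties}

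For a large number $R$ and an integer $k$, put
\[
M=Re^k,\qquad D=B(M),\qquad K=B(\sqrt R\,e^k),\qquad A=B(e^{k-2}).
\]
We always let $k\to\infty$ before $R\to\infty$. Constants may change from line to line. They may depend on $R$ unless we say otherwise.

\subsection{Hitting probabilities}

For $x,y\in K$, let $b(x,y)$ be the probability that the simple random walk from $x$ leaves $D$ before returning to $K$, and then returns at $y$. By reversibility $b$ is symmetric. By recurrence, $\es(x):=\sum_yb(x,y)$ is the probability of leaving $D$ before returning to $K$. Put
\[
\ell=\Big(\sum_x\es(x)\Big)^{-1},\qquad \bes=\ell\,\es,\qquad \Lambda=\frac\pi2(\capa K+\ell).
\]

\begin{lem}\label{hit}
We have $\hm_K=(1+O(e^{-k}))\,\bes$, $\ell=\pi^{-1}\log R+o(1)$ and $\Lambda=\log M+\kappa+o(1)$. Moreover,
\[
b(x,y)=\es(x)\,\bes(y)\,(1+h(x,y)),\qquad |h|\le CR^{-1/2}\log R,
\]
where $C$ is absolute, and $h$ has mean zero under $\bes$ in each variable separately.
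\end{lem}

\begin{proof}
Let $g_K(y)$ be $a(y)$ minus the mean of $a$ at the entrance point in $K$ of the walk from $y$. It vanishes on $K$, is harmonic elsewhere, and $\hm_K(x)=\frac14\sum_{y\sim x}g_K(y)$ \cite[Section 6.6]{LL}. At the exit points of $D$ it equals $\pi^{-1}\log R+O(e^{-k})$. Optional stopping gives $\hm_K=(\pi^{-1}\log R+O(e^{-k}))\,\es$; see also \cite[Lemma 2.5]{CP}. The first three claims follow.

By \cite[Theorem 2.1.3]{Law}, the entrance law in $K$ from any exit point of $D$ is $(1+O(R^{-1/2}\log R))\,\bes$. This bounds $h$. Its means vanish because the rows and columns of $b$ sum to $\es$.
\end{proof}

For a finite path $w$, we write $w^-$, $w^+$ and $|w|$ for its first point, last point and length.

\begin{lem}\label{rep}
Let $z\in A$. Consider the Poisson process on finite paths that start and end in $K$ and avoid $z$, with intensity
\[
\pi\alpha\,\hm_K(w^-)\,4^{-|w|}\,\hm_K(w^+).
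\]
This intensity has total mass $\pi\alpha\capa K$, and the sites of $K$ missed by all the paths have the law of $(V+z)\cap K$.
\end{lem}

\begin{proof}
Translate $z$ to $0$. By \cite[Section 2.1]{CPV}, the trace of the interlacements on $K$ is that of independent walks with transition probabilities $a(y)/4a(x)$, started from a Poisson process of intensity $\pi\alpha\,a\,\hm_K$. Such a walk follows $w$ with probability $4^{-|w|}a(w^+)/a(w^-)$. From $x\in K$ it never returns to $K$ with probability $\hm_K(x)/a(x)$, by the proof of \cite[Proposition 2.2]{CPV}. Stop each walk at its last visit to $K$.
\end{proof}

\subsection{The wired walk}

An \emph{excursion} is a path of length at least two whose endpoints lie outside $D$ and whose other points lie in $D$. For $u\ge0$, let $P_u$ be the law of the Poisson process of excursions with intensity $\pi^{-1}u^24^{-|w|}$. Let $U\subset D$ be the set of sites that it misses. This is the wired walk of \cite{AB}, at boundary local time $u^2/4\pi$ in their normalization.

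Let $G$ be $\pi/2$ times the Green's function of $D$. For $F\subset D$, a last-exit decomposition gives
\begin{equation}\label{void}
P_u(F\subset U)=\exp\Big(-\frac{u^2}2\sum_{x,y\in F}\big((G|_{F\times F})^{-1}\big)_{x,y}\Big).
\end{equation}
We use the standard estimates
\begin{equation}\label{green}
0\le G(x,y)\le\log\frac{M}{|x-y|\vee1}+C,\qquad
G(x,x)=\Lambda+\log\Big(1-\frac{|x|^2}{M^2}\Big)+o(1),
\end{equation}
the second uniformly on $D':=B(M/2)$.

Let $\varphi$ be an independent centered Gaussian field with covariance $G$. The second Ray--Knight theorem \cite{EKMRS} states that $L+\frac12\varphi^2$ has the law of $\frac12(\varphi-u)^2$. Here $L\ge0$ is the suitably normalized occupation field of the excursions in continuous time, so that $\{L=0\}=U$.

Let $\DD$ be the unit disc and $G_\DD(x,y)=\log(|1-\bar xy|/|x-y|)$. Let $X^\DD$ be the free field with covariance $G_\DD$, and let $Z=\lim_{\epsilon\to0}\epsilon^{\gamma^2/2}e^{\gamma X^\DD_\epsilon(x)}dx$ be its Liouville measure \cite{DS}. Its mean is $(1-|x|^2)^{\gamma^2/2}dx$. For finite $F\ni0$, put
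\[
W(u)=M^2e^{-u^2/2\Lambda},\qquad
Z_k^F=\frac1{W(u)}\sum_{x:\,x+F\subset U}\delta_{x/M},\qquad
c_F=P(F\subset V^{1/\alpha}).
\]

\begin{lem}\label{ab}
If $k\to\infty$ and $u/\Lambda\to\gamma$, then $(Z_k^{\{0\}},Z_k^F)$ converges in law to $(Z,c_FZ)$, as measures on $\frac12\DD$. The total masses on $\frac12\DD$ are uniformly integrable.
\end{lem}

\begin{proof}
Theorems 2.5 and 2.8 of \cite{AB}, with $\theta=\gamma^2/4=1/\alpha$, state the following. Mark each atom of $Z_k^{\{0\}}$ by the occupation field around it. Then the marked measure converges in law to the product of $cZ$ and the law of the occupation field of interlacements at level $1/\alpha$, where $c>0$ is a constant. (See \cite{BL} for the identification of their limit with $Z$.)

Uniform integrability follows from \eqref{m1} below with $\lambda=u/\Lambda$; the proof of \eqref{m1} does not use this lemma. Comparing means by \eqref{void} and \eqref{green} gives $c=1$.

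The fields vanishing on $F$ form a closed set. Hence every subsequential limit of the pair has the form $(Z,Z^F)$ with $Z^F\le c_FZ$. For $y,y'\in F$ we have $G(x+y,x+y')=G(x,x)-\frac\pi2a(y-y')+o(1)$ and $\sum_{y'}a(y-y')\hm_F(y')=\capa F$. The row sums of the inverse matrix in \eqref{void} are nonnegative, so the double sum for $x+F$ equals $(G(x,x)-\frac\pi2\capa F+o(1))^{-1}$. Therefore $P_u(x+F\subset U)/P_u(x\in U)\to c_F$. Thus $Z^F$ and $c_FZ$ have the same mean, and they coincide.
\end{proof}

\subsection{Liouville measures}

Let $\mathsf B$ be a two-sided standard Brownian motion independent of $\Xi$. Define an infinite measure on the space of finite measures by
\[
\cM(\Phi)=\int_{\mathbb R}e^{-py}E\,\Phi(e^y\nu_0)\,dy,\qquad
\nu_0(dx)=e^{\gamma\mathsf B_{\log|x|}-v|\log|x||}\,\Xi(dx).
\]
Let $\vartheta_t$ denote the push-forward under $x\mapsto e^{-t}x$. We use two published results. The first is the description of the quantum sphere by the Liouville field with two insertions \cite[Appendix B]{AHS}. In our notation it reads
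\begin{equation}\label{ahs}
\cM(\Phi)=pv\int_{\mathbb R}dt\int_{\mathbb R}e^{-py}E\,\Phi(e^y\vartheta_t\nu)\,dy .
\end{equation}
The second is the value of the unit volume reflection coefficient \cite[Section 3]{KRV} (see also \cite{RV}, where it gives the tail of a chaos measure):
\begin{equation}\label{krv}
E|\nu|^p=-\frac1p\Big(\frac{\pi\Gamma(\gamma^2/4)}{\Gamma(1-\gamma^2/4)}\Big)^p
\frac{\Gamma(\gamma^2/4-1)}{\Gamma(1-\gamma^2/4)\,\Gamma(p)} .
\end{equation}

Put $\An=\{e^{-1}\le|x|<1\}$. A bounded measurable function $\Phi$ of a measure $\mu$ is \emph{admissible} if it depends only on the restriction of $\mu$ to some bounded set, and is vaguely continuous at every $\mu$ that charges none of the circles $\{|x|=e^j\}$, $j\in\mathbb Z$. It is \emph{localized} if, in addition, it vanishes on $\{\mu(\An)<\epsilon\}$ for some $\epsilon>0$.

Let $Z^{z,R}$ be the image of $e^{\gamma^2G_\DD(z,x)}Z(dx)$ under $x\mapsto R(x-z)$. Let $J_R(y,\Phi)$ be the average of
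\[
(1-|z|^2)^{\gamma^2/2}\,E\,\Phi(e^yZ^{z,R})
\]
over the disc $\{|z|<e^{-2}/R\}$.

\begin{lem}\label{cont}
Let $\Phi$ be localized and $p<q<\alpha$. With $C$ independent of $R$ and $y$,
\[
|J_R(y,\Phi)|\le C\min\{1,R^{\gamma^2q(q-p)/2}e^{qy}\},\qquad
\lim_{R\to\infty}\int e^{-py}J_R(y,\Phi)\,dy=\cM(\Phi).
\]
\end{lem}

\begin{proof}
We can write $X^\DD(x)=\mathsf B_{-\log|x|}+X^\perp(x)-H(x)$, where $H$ is the harmonic extension of $X^\perp$ from the unit circle, and $H(0)=0$. Let $\psi_z(x)=(x+z)/(1+\bar zx)$ and $T=\log R$. We use the conformal covariance of $Z$ under $\psi_z$, and then the dilation invariance of the law of $\Xi$. They show that $Z^{z,R}$ is obtained, in law, from
\[
e^{\omega(\log|x|)}\,\Xi(dx),\qquad \omega(t)=\gamma\mathsf B_{T-t}-v(T-t),\qquad |x|<R,
\]
by two operations. We multiply by $|\psi_z'(x/R)|^{2+\gamma^2/2}e^{-\gamma H(x/R)}$, and we push forward by $x\mapsto R(\psi_z(x/R)-z)$. The process $\omega$ is independent of $(\Xi,H)$.

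On every bounded set, and uniformly in $z$, the map tends to the identity and the multiplier tends to $1$ in probability. The supremum of the multiplier there has bounded moments of all orders. On compact subsets of $\mathbb C\setminus\{0\}$, the mass of $\Xi$ has moments of all orders below $4/\gamma^2=\alpha$ \cite{Kah}. H\"older's inequality gives
\[
E\,Z^{z,R}(\An)^q\le CE\sup_{|t|\le2}e^{q\omega(t)}\le CR^{\gamma^2q^2/2-vq},
\]
and the first claim follows from Markov's inequality.

In the integral, substitute $y'=y+\omega(0)$. This weights the law of $\omega$ by $e^{p\omega(0)}$, which has mean one. By Girsanov's theorem, $\omega(t)-\omega(0)$, $t\le T$, then has the law of $\gamma\mathsf B_t-v|t|$. So the new integrand converges to $e^{-py'}E\Phi(e^{y'}\nu_0)$. By the same use of H\"older's inequality it is bounded by $Ce^{-py'}\min\{1,e^{qy'}\}$. Dominated convergence completes the proof.
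\end{proof}

\section{Proofs of Theorems \ref{t1} and \ref{t2}}

\subsection{Some estimates for the proofs}

Put
\[
S_k=|V\cap B(e^k)|,\qquad \Delta_k=S_k-S_{k-1},\qquad
\mu_{k,s}=\frac1s\sum_{x\in V}\delta_{e^{-k}x},\qquad \tau_{k,s}=\frac{k-k_s}{\sigma_s}.
\]
On pairs consisting of a site $z$ and a wired configuration, define the finite measure
\[
Q_u(\,\cdot\,)=\frac{e^{u^2/2\Lambda}}{|A|}\sum_{z\in A}E_u[\,\cdot\,;z\in U].
\]
Under $Q_u$, the symbol $V$ stands for $U-z$, also in $S_k$, $\Delta_k$ and $\mu_{k,s}$. By \eqref{void} and \eqref{green}, $Q_u$ has mass at most $2$ when $u=O(k)$ and $k$ is large. With $I_1$ the modified Bessel function, put
\[
\rho_k(u)=\beta I_1(\beta u)\,e^{-\beta^2\Lambda/2-u^2/2\Lambda},\qquad
Y(u)=2\Lambda-\gamma u+\frac{\gamma^2\Lambda}2 .
\]
The next two propositions are proved in Section \ref{tech}.

\begin{prop}\label{comp}
There is $\Theta=\Theta(\alpha)>2$ with the following property. Let $m\ge2$ be even, let $R$ be large in terms of $m$, and let $k$ be large in terms of $R$. There is a function $f\ge0$ of the wired configuration such that
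\[
Q_u(|f-1|^m)\le R^{-m/4}\qquad(0\le u\le\Theta k)
\]
and, for every function $\Psi$ of $V\cap B((\sqrt R-1)e^k)$ with $|\Psi|\le1$,
\begin{equation}\label{mix}
E\Psi=\int_0^{\Theta k}Q_u(f\Psi)\,\rho_k(u)\,du+O(e^{-2\alpha k}).
\end{equation}
\end{prop}

By H\"older's inequality,
\begin{equation}\label{hold}
Q_u(f\Psi)\le CQ_u(\Psi)^{1-1/m}\qquad\text{for }0\le\Psi\le1 .
\end{equation}
Every function to which we apply \eqref{mix} vanishes unless $S_k\ge cs$ for some $c>0$. This forces $k\ge\frac12\log s-C$. Sums over $k$ are restricted to this range, so the errors in \eqref{mix} add up to $O(s^{-\alpha})=o(s^{-p})$.

\begin{prop}\label{mom}
Let $k$ be large and $0\le u\le\Theta k$.

{\rm(i)} If $q\ge1$ and $q\lambda_0^2<4$, then uniformly in $0\le\lambda\le\lambda_0$,
\begin{equation}\label{m1}
\big(E_u|U\cap D'|^q\big)^{1/q}\le Ce^{2\Lambda-\lambda u+\lambda^2\Lambda/2}.
\end{equation}

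{\rm(ii)} If $1\le q<\alpha$, then $Q_u(\Delta_k^q)\le Ce^{qY(u)}$.

{\rm(iii)} If $0<p'<p$, there is $\gamma_1>\gamma$ such that $Q_u(S_k^{p'})\le Ce^{p'Y(u)}$ for $u\le\gamma_1\Lambda$.
\end{prop}

We first carry out the summation over scales.

\begin{lem}\label{sum}
{\rm(i)} For measurable $g\ge0$ and $\gamma_1>\gamma$,
\begin{align}
\sum_k\int_0^\infty g(Y(u))\rho_k(u)\,du&\le C\int e^{-py}g(y)\,dy,\label{w1}\\
\int_{\gamma_1\Lambda}^\infty g(Y(u))\rho_k(u)\,du&\le Ce^{-c_1k}\int e^{-py}g(y)\,dy,\label{w2}
\end{align}
where $c_1>0$ depends on $\gamma_1$.

{\rm(ii)} Suppose that $|g_{k,s}(u)|\le C\min\{1,(e^{Y(u)}/s)^q\}$ for some $q>p$. Suppose also that, for each $y$, we have $g_{k,s}(u)\to g(y)$ whenever $s\to\infty$, $\tau_{k,s}$ stays bounded and $W(u)=se^y$. Then for bounded continuous $\phi$,
\[
s^p\sum_k\phi(\tau_{k,s})\int_0^{\Theta k}g_{k,s}(u)\rho_k(u)\,du
\longrightarrow\frac{e^{-2p\kappa}}v\,E\phi(\mathcal N)\int e^{-py}g(y)\,dy .
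\]
\end{lem}

\begin{proof}
Expanding the squares gives $Y(u)=v\Lambda-\gamma(u-\gamma\Lambda)$ and
\begin{equation}\label{sq}
\frac{(u-\beta\Lambda)^2}{2\Lambda}
=pY(u)+\frac{(u-\gamma\Lambda)^2}{2\Lambda}
=p\Big(2\Lambda-\frac{u^2}{2\Lambda}\Big)+\frac{\alpha(u-\gamma\Lambda)^2}{2\Lambda}.
\end{equation}
Since $I_1(x)\le Ce^x/\sqrt{1+x}$, the first identity yields
\begin{equation}\label{gauss}
\rho_k(u)\le Ce^{-pY(u)}\,\Lambda^{-1/2}\exp\Big(-\frac{(Y(u)-v\Lambda)^2}{4\gamma^2\Lambda}\Big).
\end{equation}
Take $Y$ as the variable of integration. As $\Lambda=k+O(1)$, the sum over $k$ of the product of the last two factors is bounded uniformly in $Y$. This proves \eqref{w1}. For $u\ge\gamma_1\Lambda$ the last factor is at most $Ce^{-c_1k}$, which proves \eqref{w2}.

For (ii), \eqref{gauss} allows us to restrict to bounded $\tau_{k,s}$ and bounded $Y(u)-\log s$, with an arbitrarily small error. There $u=\gamma\Lambda+O(\sqrt\Lambda)$, so
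\[
y:=\log\frac{W(u)}s=2\Lambda-\frac{u^2}{2\Lambda}-2\kappa-\log s+o(1)
\]
is also bounded. We may thus restrict to bounded $(\tau_{k,s},y)$. In this region, $|dy/du|\to\gamma$, $\Lambda\sim k_s$, and $\gamma(u-\gamma\Lambda)=v(k-k_s)+O(1)$. We use $I_1(x)\sim e^x/\sqrt{2\pi x}$, $\beta=\alpha\gamma$, $\sigma_s^2=\gamma^2k_s/\alpha v^2$ and the second identity in \eqref{sq}. They give, uniformly in the region,
\[
s^p\rho_k(u)\,|du|=(1+o(1))\,\frac{e^{-2p\kappa}}v\,
\frac{e^{-\tau_{k,s}^2/2}}{\sqrt{2\pi}\,\sigma_s}\,e^{-py}\,|dy| .
\]
The claim follows by dominated convergence in $(\tau,y)$.
\end{proof}

Fix $q\in(p,\alpha)$ with $q\ge1$. By Proposition \ref{mom}(ii),
\begin{equation}\label{ann}
Q_u(\Delta_k>t)\le C\min\{1,(e^{Y(u)}/t)^q\},\qquad t>0 .
\end{equation}
Take $m$ with $q(1-1/m)>p$. Then \eqref{mix}, \eqref{hold} and \eqref{w1} give $\sum_kP(\Delta_k>t)\le Ct^{-p}$ for large $t$. Since $S_k=1+\Delta_1+\dots+\Delta_k$, we obtain
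\begin{equation}\label{crude}
P(S_k>s)\le C(k/s)^p,\qquad k\ge1 .
\end{equation}

The next lemma shows that annuli of small mass can be neglected.

\begin{lem}\label{small}
The quantity
\[
\limsup_{s\to\infty}s^p\sum_kE\Big[\frac{\Delta_k}s\wedge\epsilon\,;\,S_k>s\Big]
\]
is finite for $0<\epsilon\le1$, and tends to $0$ as $\epsilon\to0$.
\end{lem}

\begin{proof}
With $q$ as in \eqref{ann}, choose $\eta\in(0,1)$ and then $p'\in(0,p)$ so that
\[
q':=\min\{(1-\eta)q,\ p'+\eta\}>p .
\]
Take $\gamma_1$ from Proposition \ref{mom}(iii). Fix $m$ with $q'(1-1/m)>p$, and then fix $R$. We apply \eqref{mix} to $\Psi_k=(\Delta_k/s\wedge\epsilon)1_{\{S_k>s\}}$ and split the integral at $u=\gamma_1\Lambda$.

Let $u\le\gamma_1\Lambda$ and $y=Y(u)-\log s$. We have
\[
\Psi_k\le e^{\eta y}1_{\{S_k>s\}}+1_{\{\Delta_k>se^{\eta y}\}} .
\]
We use this for $y<0$, together with Proposition \ref{mom}(iii) and \eqref{ann}. Since also $\Psi_k\le\epsilon$, we get $Q_u(\Psi_k)\le C\min\{\epsilon,e^{q'y}\}$ for all $y$. By \eqref{hold} and \eqref{w1}, this range contributes at most
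\[
Cs^{-p}\int e^{-py}\min\{\epsilon,e^{q'y}\}^{1-1/m}dy .
\]
The integral is finite and tends to $0$ with $\epsilon$.

For $u>\gamma_1\Lambda$, put $c=c_1/2p$ and use
\[
\Psi_k\le1_{\{\Delta_k>se^{-ck}\}}+e^{-ck}1_{\{S_k>s\}} .
\]
By \eqref{hold}, \eqref{w2} and \eqref{ann}, the first term contributes at most $Ce^{-c_1k/2}s^{-p}$. By \eqref{mix} and \eqref{crude}, the second contributes at most $Ce^{-ck}k^ps^{-p}+O(e^{-2\alpha k})$. Both sums over $k\ge\frac12\log s-C$ are $o(s^{-p})$.
\end{proof}

We can now prove the main estimate of this subsection.

\begin{prop}\label{lim}
Let $\Phi$ be admissible, with $|\Phi(\mu)|\le C(\mu(\An)\wedge1)1_{\{\mu(\DD)>c\}}$ for some $c,C>0$. Then $\Phi$ is $\cM$-integrable. For bounded continuous $\phi$ and finite $F\ni0$,
\[
s^p\sum_k\phi(\tau_{k,s})\,E[\Phi(\mu_{k,s});F\subset V]
\longrightarrow\frac{e^{-2p\kappa}}v\,E\phi(\mathcal N)\,\cM(\Phi)\,c_F .
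\]
\end{prop}

\begin{proof}
Suppose first that $\Phi$ is localized. Choose $q_0\in(p,q]$ with $\eta_0:=\gamma^2q_0(q_0-p)/2<1/4$, and an even $m$ with $q_0(1-1/m)>p$. For large $R$, apply \eqref{mix} and write $f=1+(f-1)$.

If $W(u)=se^y$, the definition of $Q_u$ gives
\[
Q_u(\Phi(\mu_{k,s});F\subset V)
=\frac{M^2}{|A|}\,E_u\int_{|z|<e^{-2}/R}\Phi(e^yZ_{k,z})\,Z_k^F(dz),
\]
where $Z_{k,z}$ is the image of $Z_k^{\{0\}}$ under $x\mapsto R(x-z)$. If $\tau_{k,s}$ is bounded, then $u/\Lambda\to\gamma$ and Lemma \ref{ab} applies. The Palm law of $Z$ at $z$ is the law of $e^{\gamma^2G_\DD(z,\cdot)}Z$ \cite{DS}, and this measure charges no fixed circle. By the continuous mapping theorem and uniform integrability, the last display converges to $c_FJ_R(y,\Phi)$. The domination needed in Lemma \ref{sum}(ii) is \eqref{ann}. So the term $1$ contributes, in the limit,
\begin{equation}\label{main}
\frac{e^{-2p\kappa}}v\,E\phi(\mathcal N)\,c_F\int e^{-py}J_R(y,\Phi)\,dy .
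\end{equation}

For the term $f-1$, take a localized $\Phi_1$ with $0\le\Phi_1\le1$ and $\Phi_1=1$ on $\{\Phi\ne0\}$. Then
\[
Q_u(|f-1||\Phi|)\le\|\Phi\|_\infty R^{-1/4}Q_u(\Phi_1)^{1-1/m}.
\]
Apply Lemma \ref{sum}(ii) to $Q_u(\Phi_1)^{1-1/m}$, and then Lemma \ref{cont} with exponent $q_0$. In the limit $s\to\infty$, this term contributes at most
\[
CR^{-1/4}\int e^{-py}J_R(y,\Phi_1)^{1-1/m}dy\le CR^{\eta_0-1/4},
\]
with $C$ independent of $R$. Let $R\to\infty$. Lemma \ref{cont} and \eqref{main} give the claim for localized $\Phi$.

In general, let $\zeta_\epsilon$ be continuous and nondecreasing, equal to $0$ on $[0,\epsilon/2]$ and to $1$ on $[\epsilon,\infty)$. Then $\Phi(\mu)\zeta_\epsilon(\mu(\An))$ is localized. It differs from $\Phi$ by at most $C(\mu(\An)\wedge\epsilon)1_{\{\mu(\DD)>c\}}$. By Lemma \ref{small}, with $cs$ in place of $s$, this difference is negligible as $\epsilon\to0$. The same lemma and the localized case bound $\cM(|\Phi|\zeta_\epsilon)$ uniformly in $\epsilon$. Hence $\Phi$ is $\cM$-integrable, and we may let $\epsilon\to0$.
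\end{proof}

\subsection{Proofs of the theorems}

Let $\chi:[0,\infty)\to[0,1]$ be nondecreasing, Lipschitz and zero near $0$. Put
\[
\Phi_\chi(\mu)=\chi(\mu(\DD))-\chi(\mu(e^{-1}\DD))\ge0 .
\]
This function satisfies the assumptions of Proposition \ref{lim}. For large $s$, telescoping gives
\begin{equation}\label{tel}
\sum_k\Phi_\chi(\mu_{k,s})=\chi(|V|/s).
\end{equation}
In the same way, $\int\Phi_\chi(e^y\vartheta_t\nu)\,dt=\chi(e^y|\nu|)$. Let $\hat\mu$ denote $\mu$ normalized to mass one and dilated to have median radius one. By \eqref{ahs}, for bounded measurable $g$,
\begin{equation}\label{ev}
\frac{e^{-2p\kappa}}v\,\cM\big(\Phi_\chi(\mu)\,g(\hat\mu)\big)
=e^{-2p\kappa}E|\nu|^p\cdot Eg(\boldsymbol\mu_\gamma)\int_0^\infty\chi(t)\,p\,t^{-p-1}dt .
\end{equation}
We check in the Appendix that $e^{-2p\kappa}E|\nu|^p=C_\alpha$.

\begin{proof}[Proof of Theorem \ref{t1}]
By Proposition \ref{lim}, \eqref{tel} and \eqref{ev},
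\[
s^pE\chi(|V|/s)\longrightarrow C_\alpha\int_0^\infty\chi(t)\,p\,t^{-p-1}dt .
\]
Approximate the indicator of $(1,\infty)$ from above and from below by such functions $\chi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
Consider the finite measures
\[
\Pi_s(\,\cdot\,)=s^p\sum_kE\big[\Phi_\chi(\mu_{k,s});\,(\tau_{k,s},\mu_{k,s},V)\in\,\cdot\,\big].
\]
Apply Proposition \ref{lim} to $\Phi_\chi(\mu)e^{-\int g\,d\mu}$, for continuous $g\ge0$ of compact support. With the vague topology in the second coordinate, we obtain
\begin{equation}\label{pi}
\Pi_s\Longrightarrow\frac{e^{-2p\kappa}}v\;\mathrm{Law}(\mathcal N)\otimes(\Phi_\chi\cM)\otimes\mathrm{Law}(V^{1/\alpha}).
\end{equation}

We show that no mass escapes to infinity. For $j\ge1$, put $\Phi^{(j)}(\mu)=(\mu(\An)\wedge1)\,\chi(\mu(e^{-j}\DD))$. Telescoping again,
\[
\sum_k\Phi_\chi(\mu_{k,s})\Big(1\wedge\frac{|V\setminus B(e^{k+j})|}s\Big)
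\le\sum_i\Big(1\wedge\frac{\Delta_i}s\Big)\sum_{k<i-j}\Phi_\chi(\mu_{k,s})
\le\sum_i\Phi^{(j)}(\mu_{i,s}).
\]
By Proposition \ref{lim}, $s^p$ times the mean of the right-hand side converges to a constant multiple of $\cM(\Phi^{(j)})$. This tends to $0$ as $j\to\infty$, by dominated convergence. So \eqref{pi} also holds with the weak topology.

Almost surely, $r\mapsto\nu(r\DD)$ is continuous and strictly increasing. Hence the median radius and $\hat\mu$ are continuous functions of $\mu$ at $\cM$-almost every point. In particular, $\log r_V-k$ is tight under $\Pi_s$, so we may replace $\tau_{k,s}$ by $(\log r_V-k_s)/\sigma_s$. Neither this variable nor $\hat\mu_{k,s}$ depends on $k$. By \eqref{tel} and \eqref{ev}, for bounded continuous $g\ge0$,
\[
s^pE\Big[\chi\Big(\frac{|V|}s\Big)\,g\Big(\frac{\log r_V-k_s}{\sigma_s},\hat\mu_{0,s},V\Big)\Big]
\longrightarrow C_\alpha\,Eg(\mathcal N,\boldsymbol\mu_\gamma,V^{1/\alpha})\int_0^\infty\chi(t)\,p\,t^{-p-1}dt,
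\]
with independent arguments on the right. Approximate the indicator of $(t,\infty)$, $t\ge1$, by functions $\chi$, and divide by $s^pP(|V|>s)$.
\end{proof}

\section{Symmetrization and moment arguments}\label{tech}

It remains to prove Propositions \ref{comp} and \ref{mom}.

\subsection{Claims}

The first lemma says that a weak dependence between consecutive terms of a sequence almost disappears when their order is forgotten, uniformly in the length. De Bernardini, Gallesco and Popov \cite{BGP} proved a statement of this kind in total variation, using soft local times. We need all moments of the density.

\begin{lem}\label{sym}
Let $m\ge2$ be even and let $\xi_1,\dots,\xi_n$, $n\ge2$, be i.i.d. Suppose that, for all $w$,
\[
|h|\le\epsilon,\qquad |Eh(w,\xi_1)|\vee|Eh(\xi_1,w)|\le\frac\epsilon{\sqrt n},\qquad |Eh(\xi_1,\xi_2)|\le\frac\epsilon n .
\]
For $J\subset\{1,\dots,n-1\}$, put
\[
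f_J=\frac1{n!}\sum_{\sigma\in\mathfrak S_n}\prod_{i\in J}\big(1+h(\xi_{\sigma(i)},\xi_{\sigma(i+1)})\big).
\]
There is $C_m$, depending only on $m$, such that $\|f_J-1\|_m\le C_m\epsilon$ whenever $\epsilon\le1/C_m$.
\end{lem}

The second lemma bounds the moments of level sets of the free field, with the correct logarithmic factor. Put $\Gamma_t=\{x\in D':|\varphi_x-u|\le t\}$.

\begin{lem}\label{level}
Let $t>0$, $q\ge1$ and $q\lambda_0^2<4$. Uniformly in $u\ge0$ and $0\le\lambda\le\lambda_0$,
\[
\big(E|\Gamma_t|^q\big)^{1/q}\le C\Lambda^{-1/2}e^{2\Lambda-\lambda u+\lambda^2\Lambda/2}.
\]
\end{lem}

\subsection{Proofs of the lemmas and propositions}

\begin{proof}[Proof of Lemma \ref{sym}]
Expand $(f_J-1)^m$. The terms are indexed by $m$-tuples of nonempty sets of directed edges on $\{1,\dots,n\}$, each set being a union of disjoint directed paths. A term is a coefficient times the product of $h(\xi_i,\xi_j)$ over all the edges $(i,j)$. Suppose that it has $l$ edges, counted with multiplicity, and that they cover $d$ vertices. Then $l\ge m$ and $d\le2l\wedge n$.

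A given union of paths with $j$ edges consists of consecutive pairs of a uniform permutation with probability $(n-j)!/n!\le(e/n)^j$. So the coefficient is at most $(e/n)^l$.

To count the terms with given $l$ and $d$, choose the vertices, then the tails of the edges in each of the $m$ sets, and then the head of each edge. This gives at most $(en/d)^d\,2^{md}\,d^l$ terms.

To bound the mean of the product, integrate first over the vertices of degree one. An edge with one such endpoint gives at most $\epsilon/\sqrt n$, and an edge with two gives at most $\epsilon/n$. Every other edge gives at most $\epsilon$. There are at least $2(d-l)$ vertices of degree one. So the mean is at most $\epsilon^ln^{-(d-l)_+}$ in absolute value.

The total for given $l$ and $d$ is therefore at most
\[
(C\epsilon)^l\,(n/d)^{d-l}\,n^{-(d-l)_+}\le(C\epsilon)^l,
\]
where $C$ depends only on $m$. Summing over $d\le2l$ and $l\ge m$ proves the lemma.
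\end{proof}

\begin{proof}[Proof of Proposition \ref{comp}]
A \emph{piece} is a finite path in $D$ that starts and ends in $K$. By a last-exit decomposition,
\[
\varpi(w)=\ell\,\es(w^-)\,4^{-|w|}\,\es(w^+)
\]
is a probability on pieces, under which each endpoint has law $\bes$. Write $h(w,w')=h(w^+,w'^-)$. This has mean zero under $\varpi$ in each variable.

Fix $z\in A$. From each path in Lemma \ref{rep}, remove those segments between consecutive visits to $K$ that leave $D$. What remains is a sequence $(w_1,\dots,w_j)$ of pieces avoiding $z$. By Lemma \ref{hit}, its intensity is
\[
(1+O(e^{-k}))\,\pi\alpha\ell\prod_{i\le j}\varpi(w_i)\prod_{i<j}\big(1+h(w_i,w_{i+1})\big).
\]
List the pieces of all the paths in uniformly random order. The probability of obtaining a list $(w_1,\dots,w_n)$ of pieces avoiding $z$ is then
\begin{equation}\label{list}
d_n\,f(w_1,\dots,w_n)\prod_{i\le n}\varpi(w_i),\qquad
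\sum_{n\ge0}d_nt^n=\exp\Big(\pi\alpha\Big(\frac{\ell t}{1-t}-\capa K\Big)\Big).
\end{equation}
For $n\le\Theta^2k^2$, the function $f$ is $1+O(k^2e^{-k})$ times a convex combination of the functions $f_J$. The set $J$ records which consecutive pieces belong to the same path.

Under $P_u$, each excursion that meets $K$ contains one maximal piece. The number $n$ of these pieces is Poisson with mean $u^2/\pi\ell$, and they are i.i.d.\ with law $\varpi$. Put
\[
\mathfrak m(du)=e^{-\beta^2\Lambda/2}\big(\delta_0(du)+\beta I_1(\beta u)\,du\big).
\]
The power series of $I_1$ gives $\int e^{-u^2/2x}\,\mathfrak m(du)=e^{2\alpha(x-\Lambda)}$ for $x>0$. Taking $x=\pi\ell/2(1-t)$, we find that $\int P_u(n=j)\,\mathfrak m(du)=d_j$ for every $j$. Thus \eqref{list} yields the exact identity
\begin{equation}\label{exact}
E[\Psi;n\le\Theta^2k^2]=\int E_u[f\Psi;\,z\in U,\ n\le\Theta^2k^2]\,\mathfrak m(du),
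\end{equation}
where $\Psi$ is evaluated at $U-z$ on the right. We redefine $f=1$ for $n>\Theta^2k^2$.

Next we estimate $f$. Given $z\in U$ and $n$, the pieces are i.i.d.\ with law $\varpi$ conditioned to avoid $z$. The $\varpi$-probability of hitting $z$ is $\delta=\pi\ell/2G(z,z)\le(\log R)/k$. Since $h$ has mean zero under $\varpi$, its means under the conditioned law are at most $2\delta\|h\|_\infty$ in one variable and $4\delta^2\|h\|_\infty$ in both. For $2\le n\le\Theta^2k^2$, Lemma \ref{sym} therefore applies with $\epsilon=C\Theta^2R^{-1/2}\log^3R$ and an absolute $C$. For $n\le1$ we have $f_J=1$. Hence
\[
E_u\big[|f-1|^m\,\big|\,z\in U,\ n\big]\le\tfrac12R^{-m/4}
\]
for all $n$, if $R$ and then $k$ are large. This gives the first claim.

It remains to check that four terms are $O(e^{-2\alpha k})$ if $\Theta=\Theta(\alpha)$ is large.
\begin{enumerate}
\item The atom of $\mathfrak m$ has mass $e^{-2\alpha\Lambda}$.
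\item Since $G(z,z)\le2k$, the range $u>\Theta k$ contributes at most $C\int_{\Theta k}^\infty e^{\beta u-u^2/4k}du$ to \eqref{exact}.
\item For $u\le\Theta k$ and $\ell\ge1$, a Poisson tail bound gives $P_u(n>\Theta^2k^2\mid z\in U)\le e^{-ck^2}$.
\item For the interlacements, the number of paths is Poisson with mean at most $3\alpha k$. The function $1/a(\cdot-z)$ is superharmonic for the conditioned walk. So after each exit from $D$, this walk never returns to $K$ with probability at least $1/k$. The number of pieces of a path is thus dominated by a geometric variable of mean $k$. It follows that $Ee^{n/4k}\le e^{3\alpha k}$, and $P(n>\Theta^2k^2)\le e^{3\alpha k-\Theta^2k/4}$.
\end{enumerate}
Averaging \eqref{exact} over $z\in A$ now gives \eqref{mix}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{level}]
We may assume that $q>1$. We use Kahane's convexity inequality and moment bound \cite{Kah} in the following form. Let $X$ be a centered Gaussian field of bounded variance on the unit square, with covariance at most $\lambda_0^2\log(1/|x-y|)+c_0$, where $c_0\ge0$. If $q\lambda_0^2<4$, then
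\[
E\Big(\int e^{X(x)-EX(x)^2/2}dx\Big)^q\le Ce^{c_0q(q-1)/2}.
\]
By \eqref{green}, every lattice square $\square$ of side $r\le2M$ therefore satisfies
\begin{equation}\label{kah}
E\Big(\sum_{x\in\square\cap D'}e^{\lambda\varphi_x}\Big)^q\le CM^{(2+\lambda^2/2)q}\,(r/M)^{\xi},\qquad
\xi:=2q-\frac{\lambda_0^2q(q-1)}2>2 .
\end{equation}
Also, if $X$ is a Gaussian variable with any mean and with variance at least $c\Lambda$, then exponential tilting gives
\begin{equation}\label{tilt}
P(|X-u|\le t)\le C\Lambda^{-1/2}\,Ee^{\lambda(X-u)},
\end{equation}
uniformly for bounded $\lambda\ge0$.

Cover $D'$ by a grid of squares of side $r=\lceil\sqrt M\rceil$. Divide them into $16$ classes so that, within a class, the concentric squares of side $3r$ are disjoint and not adjacent. Fix a class, and condition on $\varphi$ outside its enlarged squares. The variables $N_\square=|\Gamma_t\cap\square|$ become independent, and each $\varphi_x$, $x\in\square$, retains a variance of at least $c\Lambda$. Write $E'$ for the conditional mean. Rosenthal's inequality for nonnegative variables gives
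\[
E\Big(\sum_\square N_\square\Big)^q\le CE\Big(\sum_\square E'N_\square\Big)^q+C\sum_\square EN_\square^q .
\]
The first term has the required bound, by \eqref{tilt}, Jensen's inequality, and \eqref{kah} for a square containing $D'$. For the second, use $N_\square\le C\sum_{x\in\square\cap D'}e^{\lambda(\varphi_x-u)}$ and \eqref{kah}. It is at most $C(M^{2+\lambda^2/2}e^{-\lambda u})^q(r/M)^{\xi-2}$, and $(r/M)^{\xi-2}\le C\Lambda^{-q/2}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{mom}]
As in \cite{AB}, we pass from unvisited sites to a level set by the Ray--Knight theorem. The set $\{x\in D':2L_x+\varphi_x^2\le1\}$ has the law of $\Gamma_1$, and it contains $\{x\in U\cap D':|\varphi_x|\le1\}$.

(i) We have $P(|\varphi_x|\le1)\ge c\Lambda^{-1/2}$. Jensen's inequality given $U$ yields $E|\Gamma_1|^q\ge c\Lambda^{-q/2}E_u|U\cap D'|^q$. Apply Lemma \ref{level}.

(ii) Let $z\in A$ and $A'=B(2e^k)\setminus B(\frac32e^{k-2})$, so that $\Delta_k\le|U\cap A'|$. For $x\in A'$ we have $G(x,z)\le C$. Hence the probability of $|\varphi_x|\le1$ given $|\varphi_z|\le1$ is still at least $c\Lambda^{-1/2}$. As in (i),
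\[
E_u\big[|U\cap A'|^q;z\in U\big]\le C\Lambda^{(q+1)/2}E\big[|\Gamma_1\cap A'|^q;z\in\Gamma_1\big].
\]
Given the field on $A'$, the variance of $\varphi_z$ is at least $c\Lambda$. By \eqref{tilt} with $\lambda=u/\Lambda\le\Theta$, the right-hand side is at most
\[
C\Lambda^{q/2}E\big[e^{\lambda(\varphi_z-u)}|\Gamma_1\cap A'|^q\big].
\]
The exponential has mean at most $Ce^{-u^2/2\Lambda}$. Weighting by it shifts the field by $\lambda G(z,\cdot)$, which is bounded on $A'$. So the last display is at most $C\Lambda^{q/2}e^{-u^2/2\Lambda}E|\Gamma_t|^q$ for some constant $t$. Apply Lemma \ref{level} with $\lambda_0=\lambda=\gamma$, and average over $z$.

(iii) Since $1+p'<\alpha$, we can choose $\gamma_1>\gamma$ with $(1+p')\gamma_1^2<4$. Let $N$ be the $L^{1+p'}$ norm of $|U\cap D'|$. Then
\[
Q_u(S_k^{p'})\le CM^{-2}e^{u^2/2\Lambda}\,N\cdot N^{p'} .
\]
Bound the first factor $N$ by \eqref{m1} with $\lambda=u/\Lambda\le\gamma_1$, and the second by \eqref{m1} with $\lambda=\gamma$.
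\end{proof}

\section{Appendix}

\subsection{Computation of the constant}

We have $\gamma^2/4=1/\alpha$, $p\,\Gamma(p)=\Gamma(\alpha)$ and $-\Gamma(1/\alpha-1)=\alpha\Gamma(1/\alpha)/(\alpha-1)$. So \eqref{krv} becomes
\[
E|\nu|^p=\frac{\alpha\,\pi^{\alpha-1}}{(\alpha-1)\Gamma(\alpha)}\Big(\frac{\Gamma(1/\alpha)}{\Gamma(1-1/\alpha)}\Big)^\alpha .
\]
Since $e^{2\kappa}=8e^{2\gamma_E}$, this gives $e^{-2p\kappa}E|\nu|^p=C_\alpha$.

\begin{rem}
We have $C_\alpha\to1$ as $\alpha\downarrow1$, in keeping with $|V^1|=\infty$. For $\alpha=2$ we have $k_s=\log s$, and Theorem \ref{t1} gives $E[|V|\wedge s]\sim2\pi e^{-2\kappa}\log s$. This is consistent with the formula $E|V\cap B(r)|\sim2\pi e^{-2\kappa}\log r$ of \cite[Theorem 2.5]{CPV}.
\end{rem}

\end{document}
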